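\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\proof{\noindent {\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\idof}{\mathrm{idof}}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{proposition}[theorem]{PROPOSITION}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{algorithm}[theorem]{ALGORITHM}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Generic Rigidity in 3-Space from One Explicit Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deciding whether a graph is generically rigid in $3$-space means finding the rank of a matrix of indeterminates. A deterministic polynomial time algorithm for this was found only recently. We show that no search is needed. For each $n$ we write down one rational matrix of polynomial size, with a block of $N$ rows for each pair of vertices. For every graph on $n$ vertices, the generic rank is the rank of the rows belonging to its edges, divided by $N$ and rounded up. The entries are moments of boxes with integer corners.

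It follows that generic rigidity in $3$-space can be decided in deterministic $\NC^2$, and so in space $O(\log^2 n)$. The same bound holds for finding implied edges, rigid clusters and a cheapest isostatic subgraph, for deciding whether there are $k$ edge-disjoint rigid spanning subgraphs, and for counting the degrees of freedom transmitted between two sites.
\end{abstract}

\section{Introduction}

A central problem of rigidity theory is to recognize the graphs whose generic bar and joint frameworks in $3$-space are isostatic \cite{gss,whiteley}. One isostatic realization is enough to settle the question for a given graph, and a random realization will almost surely do. The difficulty has always been to reach the answer without random choices.

For a long time this was possible only for special classes. The theorems of Cauchy and Dehn give the triangulated spheres \cite{gluck}. Finbow-Singh and Whiteley \cite{fw} used vertex splitting to treat spheres modified by blocks and holes. They conjectured that this class could be recognized by counting, and so by the pebble game \cite{pebble}. Cruickshank, Kitson and Power \cite{ckp} confirmed the count when there is a single block or a single hole, and showed that it fails in general.

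The general problem has now been solved in three stages. Clinch, Jackson and Tanigawa \cite{cjt1,cjt2} showed that there is a unique maximal abstract $3$-rigidity matroid, and gave a formula for its rank. Graver's conjecture, that this matroid is the generic rigidity matroid, was proved in \cite{graverproof}. Finally, a deterministic polynomial time algorithm was given in \cite{polytime}, drawing on the work of Arvind, Chatterjee and Mukhopadhyay \cite{acm} on matrices of partially commuting variables.

In this paper we replace the algorithm by a closed formula. For positive integers $v$ and $m$, let
\begin{equation}\label{eq:T}
T_v^{(m)}=\left(\frac{v^{\,i+j+1}}{i+j+1}\right)_{0\le i,j<m}
=\left(\int_0^v t^{\,i+j}\,dt\right)_{0\le i,j<m}.
\end{equation}
Let $G$ be a graph on the vertices $1,\dots,n$, with $n\ge3$, and put
$$A_v=T_v^{(m)},\qquad B_v=T_v^{(m^2)},\qquad C_v=T_v^{(m^4)},\qquad N=m^7 .$$
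We form a matrix $M_m(G)$ of $N\times N$ blocks, with one block row for each edge and three block columns for each vertex. The row of the edge $uv$, $u<v$, has the Kronecker products
\begin{equation}\label{eq:row}
(A_u-A_v)\otimes B_1\otimes C_1,\qquad
A_1\otimes(B_u-B_v)\otimes C_1,\qquad
A_1\otimes B_1\otimes(C_u-C_v)
\end{equation}
under $u$, their negatives under $v$, and zeros elsewhere. Write $r(G)$ for the rank of $G$ in the generic $3$-dimensional rigidity matroid.

\begin{theorem}[The Rank Formula]\label{thm:intro}
Let $m=27n^3$. Then for every graph $G$ on $n$ vertices,
$$r(G)=\left\lceil \frac{\rank M_m(G)}{m^7}\right\rceil .$$
Consequently $r(G)$ can be computed in deterministic $\NC^2$.
\end{theorem}

The rows of an edge do not depend on the rest of the graph, so the one matrix $M_m(K_n)$ serves for all graphs on $n$ vertices. As far as we know, no deterministic algorithm using polylogarithmic parallel time, or polylogarithmic space, was available for this problem. Such an algorithm must in particular decide bipartite perfect matching (\S\ref{sec:matching}).

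The proof has the following steps:
\begin{enumerate}
\item[(i)] show that, when the variables of a linear matrix are replaced by the matrices (\ref{eq:T}), the rank per unit of block size drops by very little (Section~\ref{sec:moments});
\item[(ii)] show that, when each coordinate axis is given its own tensor factor, the rank per unit of block size cannot exceed $r(G)$ (\S\ref{sec:upper});
\item[(iii)] apply the replacement to the three axes in turn (\S\ref{sec:sequence});
\item[(iv)] conclude that the rank per unit of block size lies between $r(G)-1$ and $r(G)$ (\S\ref{sec:main}).
\end{enumerate}

Two earlier ideas guide these steps. The use of partially commuting variables in rigidity is due to \cite{polytime}, and step (ii) is a self-contained version of that idea. It is the only step which uses \cite{cjt2} and \cite{graverproof}. Step (i) counts the zeros of a Wronskian. This device goes back at least to Eisenbud and Harris \cite{eh}. Guruswami and Kopparty \cite{gk} used it to build subspace designs, and such designs lie behind the recent parallel algorithm for bipartite matching \cite{matching}. Our contribution is the explicit formula for rigidity, and its consequences in Sections~\ref{sec:algorithms} and~\ref{sec:allostery}.

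The matrix has $O(n^{22})$ columns. The theorem is therefore a statement about the structure and complexity of the problem, and it does not give a practical replacement for the pebble game.

\section{Basic Vocabulary and Concepts}\label{sec:basic}

All graphs are simple and have vertex set $V=\{1,\dots,n\}$, with $n\ge3$. We identify a graph with its set of edges, and write $K(S)$ for the set of all pairs in $S\subseteq V$.

\subsection{Generic rigidity}

A {\it framework} $(G,p)$ is a graph together with points $p_v=(x_v,y_v,z_v)$ in $\R^3$. Its {\it rigidity matrix} has one row for each edge and three columns for each vertex. The row of $uv$ has $p_u-p_v$ under $u$, has $p_v-p_u$ under $v$, and is zero elsewhere. The kernel is the space of {\it infinitesimal motions}.

The {\it generic rank} $r(G)$ is the rank of this matrix when the $3n$ coordinates are indeterminates. It is the rank function of the {\it generic rigidity matroid} on the edges of $K_n$, and $r(G)\le 3n-6$. The graph is {\it rigid} if $r(G)=3n-6$, {\it independent} if $r(G)=|G|$, and {\it isostatic} if it is both. A pair $e$ is {\it implied} by $G$ if $r(G+e)=r(G)$. The implied pairs form the {\it closure} of $G$. We recall that $K_5$ with any one edge removed has rank $9$, as does $K_5$ itself \cite{gss}.

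\begin{definition}
{\rm A {\it proper $K_5$-sequence} is a sequence $D_1,\dots,D_t$, $t\ge0$, of edge sets of copies of $K_5$ in $K_n$, such that each $D_i$ has an edge outside $D_1\cup\dots\cup D_{i-1}$.}
\end{definition}

We will use the following theorem. In \cite{cjt2} the formula is proved for the unique maximal abstract $3$-rigidity matroid, and in \cite{graverproof} that matroid is shown to be the generic rigidity matroid. See \cite{jjv} for the relation to the conjectures of Dress and Whiteley.

\begin{theorem}[\cite{cjt2,graverproof}]\label{thm:sequence}
For every graph $G\subseteq K_n$,
$$r(G)=\min\ \bigl(\,|G\cup D_1\cup\dots\cup D_t|-t\,\bigr),$$
where the minimum is over all proper $K_5$-sequences in $K_n$.
\end{theorem}

\subsection{Parallel computation}

A function is in $\NC^2$ if it is computed by a logspace-uniform family of Boolean circuits of bounded fan-in, polynomial size and depth $O(\log^2 n)$. It can then be computed in polynomial time, and also in space $O(\log^2 n)$. We need two standard facts \cite{berkowitz,cook}: the product of a list of integers, and the characteristic polynomial of an integer matrix, can be computed in $\NC^2$.

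For an integer matrix $M$, the nullity of $M$ is the multiplicity of $0$ as a root of the characteristic polynomial of the symmetric matrix $M^{T}M$. So the rank of an integer matrix can be computed in $\NC^2$.

\section{Substituting Moment Matrices}\label{sec:moments}

Throughout this section $\K$ is a field of characteristic zero. Integrals of polynomials are taken formally. We identify $\K^m$ with the polynomials of degree less than $m$, through their coefficients. Then entry $i$ of $T_v^{(m)}f$ is $\int_0^v t^if(t)\,dt$.

\subsection{Counting the zeros of a Wronskian}

Let $W$ be a space of polynomials with basis $g_1,\dots,g_d$. Its {\it Wronskian} $\Wr(W)$ is the determinant of the matrix of derivatives $g_j^{(i)}$, $0\le i<d$. In characteristic zero it is a nonzero polynomial, and a change of basis only multiplies it by a nonzero constant.

\begin{lemma}\label{lem:wronskian}
Let $W\subseteq\K[s]$ have dimension $w+b$.
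\begin{itemize}
\item[(a)] Suppose that $W$ has a subspace of dimension $w$ whose members vanish to order at least $\ell$ at a point. Then $\Wr(W)$ vanishes there to order at least $w(\ell-b)$.
\item[(b)] Suppose that all members of $W$ have degree less than $2m$, and that $W$ has a subspace of dimension $b$ whose members have degree less than $m$. Then
$$\deg\Wr(W)\le (b+2w)m-b^2-bw-w^2 .$$
\end{itemize}
\end{lemma}

\proof Each term of the determinant involves a total of
$$\binom{w+b}{2}=\binom w2+\binom b2+wb$$
differentiations.

(a) Choose a basis of the subspace whose members have distinct orders of vanishing at the point, and extend it to a basis of $W$ with the same property. The orders add up to at least $w\ell+\binom w2+\binom b2$. Each differentiation lowers an order by at most one, so each term vanishes to order at least $w\ell-wb$.

(b) In the same way, choose a basis with distinct degrees which extends a basis of the subspace. The degrees add up to at most
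$$b(m-1)-\binom b2+w(2m-1)-\binom w2 .$$
Subtracting the number of differentiations gives the bound. \qed

\subsection{The substitution lemma}

\begin{lemma}[Substitution]\label{lem:substitution}
Let $L_1,\dots,L_n$ be matrices of the same shape over $\K$, and suppose that $\sum_v x_vL_v$ has rank $r$ over $\K(x_1,\dots,x_n)$. Then for every $m$,
$$\rank \sum_{v=1}^n L_v\otimes T_v^{(m)}\ \ge\ r\,(m-nr).$$
\end{lemma}

\proof Put $e=nr$. We may assume that $r\ge1$ and $m>e$. By keeping only $r$ independent columns of $\sum x_vL_v$, we may also assume that the $L_v$ have exactly $r$ columns.

The substituted matrix acts on vectors $\xi(t)$ of $r$ polynomials of degree less than $m$. Those $\xi$ which are divisible by $t^e$ form a space of dimension $r(m-e)$. We show that no nonzero member of this space is in the kernel.

Suppose that $\xi$ is such a member. Then
\begin{equation}\label{eq:kernel}
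\sum_{v=1}^n L_v\int_0^v q(t)\,\xi(t)\,dt=0
\end{equation}
for every polynomial $q$ of degree less than $m$. Write $\xi=\sum_{j=1}^w u_jf_j$, where the vectors $u_j\in\K^r$ are linearly independent, and the polynomials $f_j$ are linearly independent, divisible by $t^e$ and of degree less than $m$. Here $1\le w\le r$. Define
$$F_j(s)=\int_0^s(s-t)^{m-1}f_j(t)\,dt,\qquad
F_{j,v}(s)=\int_0^v(s-t)^{m-1}f_j(t)\,dt .$$
These polynomials have three properties.
\begin{itemize}
\item[(i)] Each $F_{j,v}$ has degree less than $m$.
\item[(ii)] The map $f_j\mapsto F_j$ takes $t^i$ to a nonzero multiple of $s^{m+i}$. So the $F_j$ have degree less than $2m$, they are divisible by $s^{m+e}$, and they are linearly independent modulo the polynomials of degree less than $m$.
\item[(iii)] The difference $F_j-F_{j,v}=\int_v^s(s-t)^{m-1}f_j(t)\,dt$ is divisible by $(s-v)^m$.
\end{itemize}

Let $W_0$ be the span of the $nw$ polynomials $F_{j,v}$, and let $b=\dim W_0$. Applying (\ref{eq:kernel}) to the coefficient of each power of $s$ in $(s-t)^{m-1}$ gives
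\begin{equation}\label{eq:relations}
\sum_{v,j}(L_vu_j)\,F_{j,v}(s)=0 .
\end{equation}
The $w$ vectors $\sum_v x_vL_vu_j$ are independent over $\K(x)$, since $\sum x_vL_v$ has independent columns. They are combinations of the vectors $L_vu_j$. Hence the matrix with columns $L_vu_j$ has rank at least $w$, and its rows give, by (\ref{eq:relations}), at least $w$ independent linear relations among the $F_{j,v}$. Therefore
$$g:=(n-1)w-b\ \ge\ 0 .$$
In particular $b<e<m$.

Now let $W$ be the span of $W_0$ and $F_1,\dots,F_w$. By (i) and (ii), $\dim W=w+b$. For each $v$, the polynomials $F_j-F_{j,v}$ span a subspace of dimension $w$. By (iii) and Lemma~\ref{lem:wronskian}(a), $\Wr(W)$ vanishes to order at least $w(m-b)$ at each of the points $1,\dots,n$. By (ii), it vanishes to order at least $w(m+e-b)$ at $0$. Comparing with Lemma~\ref{lem:wronskian}(b), we obtain
$$nw(m-b)+w(m+e-b)\ \le\ (b+2w)m-b^2-bw-w^2 .$$
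This rearranges to
$$g\,(m-b)+w\,(e-b+w)\ \le\ 0 .$$
The first term is nonnegative and the second is positive, which is a contradiction. \qed

The lemma is one-sided. For a general linear matrix the substitution can increase the rank per unit of block size, because the $T_v^{(m)}$ do not commute. Our next task is to arrange the substitution so that this cannot happen for the rigidity matrix.

\section{The Main Theorem}\label{sec:theorem}

\subsection{Frameworks with matrix coordinates}\label{sec:upper}

\begin{definition}
{\rm Let $X=(X_v)$, $Y=(Y_v)$ and $Z=(Z_v)$ be lists of $n$ square matrices, of sizes $a$, $b$ and $c$ respectively, over a field of characteristic zero. The {\it block rigidity matrix} $R(G;X,Y,Z)$ is defined by (\ref{eq:row}), with $X,Y,Z$ in place of $A,B,C$. Its {\it block size} is $N=abc$.}
\end{definition}

Suppose first that $a=b=c=1$ and that the entries $x_v,y_v,z_v$ are indeterminates. Then $R(G;x,y,z)$ is the generic rigidity matrix, with the three columns of each vertex multiplied by $y_1z_1$, $x_1z_1$ and $x_1y_1$. So
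\begin{equation}\label{eq:scalar}
\rank R(G;x,y,z)=r(G).
\end{equation}
The purpose of these extra factors is to make every entry homogeneous linear in each of the three lists.

\begin{proposition}\label{prop:upper}
For every graph $G$ and all lists $X,Y,Z$,
$$\rank R(G;X,Y,Z)\le N\,r(G).$$
\end{proposition}

\proof Specializing indeterminates cannot increase a rank. So we may assume that all entries of $X,Y,Z$ are independent indeterminates over $\Q$. We first show that, in any copy $D$ of $K_5$, the block row of each edge lies in the row space of the other nine.

Multiply each block row on the left by $(X_1\otimes Y_1\otimes Z_1)^{-1}$, and put
$$\xi_v=X_1^{-1}X_v\otimes I\otimes I,\qquad
\eta_v=I\otimes Y_1^{-1}Y_v\otimes I,\qquad
\zeta_v=I\otimes I\otimes Z_1^{-1}Z_v .$$
A vector in the kernel assigns to each vertex three vectors $\alpha_v,\beta_v,\gamma_v$ of length $N$. The equation of the edge $uv$ is now
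\begin{equation}\label{eq:edge}
(\xi_u-\xi_v)(\alpha_u-\alpha_v)+(\eta_u-\eta_v)(\beta_u-\beta_v)+(\zeta_u-\zeta_v)(\gamma_u-\gamma_v)=0 .
\end{equation}
Matrices belonging to different axes commute, since they act on different tensor factors. Hence for any six vectors $\tau_1,\tau_2,\tau_3,\rho_1,\rho_2,\rho_3$ of length $N$, the assignment
\begin{equation}\label{eq:trivial}
\alpha_v=\tau_1+\zeta_v\rho_2-\eta_v\rho_3,\quad
\beta_v=\tau_2+\xi_v\rho_3-\zeta_v\rho_1,\quad
\gamma_v=\tau_3+\eta_v\rho_1-\xi_v\rho_2
\end{equation}
satisfies (\ref{eq:edge}) for every pair $uv$.

Consider the specialization $X_v=x_vI$, $Y_v=y_vI$, $Z_v=z_vI$, with $x_v,y_v,z_v$ indeterminates. It turns (\ref{eq:trivial}), on the five vertices of $D$, into $N$ copies of the rigid motions of five non-collinear points. These form a space of dimension $6N$. So before specialization the solutions (\ref{eq:trivial}) also form a space of dimension $6N$ on those vertices, and
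$$\rank R(D;X,Y,Z)\le 15N-6N=9N .$$
The same specialization, with (\ref{eq:scalar}), shows that $\rank R(D-e;X,Y,Z)\ge 9N$ for each edge $e$ of $D$. The two row spaces are therefore equal, as we claimed.

By Theorem~\ref{thm:sequence}, there is a proper $K_5$-sequence $D_1,\dots,D_t$ such that $H=G\cup D_1\cup\dots\cup D_t$ has $r(G)+t$ edges. Choose $e_i\in D_i$ outside $D_1\cup\dots\cup D_{i-1}$. These $t$ edges are distinct, and $D_i$ contains no $e_j$ with $j>i$. By induction on $i$, the block row of $e_i$ lies in the row space of $H-\{e_1,\dots,e_t\}$. That graph has $r(G)$ edges, so its block rows span a space of dimension at most $Nr(G)$. This space contains all the rows of $G$. \qed

\subsection{The substitution sequence}\label{sec:sequence}

We now pass from $R(G;x,y,z)$ to $M_m(G)=R(G;A,B,C)$, one axis at a time. Each step enlarges the matrix, so the next step needs larger moment matrices. This is the reason for the sizes $m$, $m^2$ and $m^4$.

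\begin{proposition}\label{prop:lower}
Let $m\ge3n^2$ and $\theta=1-3n^2/m$. Then for every graph $G$,
$$\rank M_m(G)\ \ge\ \theta^3\,m^7\,r(G).$$
\end{proposition}

\proof Let $r_0,r_1,r_2,r_3$ be the ranks of
$$R(G;x,y,z),\qquad R(G;A,y,z),\qquad R(G;A,B,z),\qquad R(G;A,B,C),$$
respectively. By (\ref{eq:scalar}), $r_0=r(G)$.

\medskip\noindent{\bf Step 1.} The first matrix has the form $\sum x_vL_v$ over $\K=\Q(y,z)$, and the second is $\sum L_v\otimes A_v$. Since there are $3n$ columns, $r_0\le 3n$. Lemma~\ref{lem:substitution} gives
$$r_1\ge r_0\,(m-3n^2)=\theta\, m\, r_0 .$$

\noindent{\bf Step 2.} The second matrix has the form $\sum y_vL'_v$ over $\K=\Q(z)$, and the third is $\sum L'_v\otimes B_v$. Now $r_1\le 3nm$, so
$$r_2\ge r_1\,(m^2-3n^2m)=\theta\, m^2\, r_1 .$$

\noindent{\bf Step 3.} The third matrix has the form $\sum z_vL''_v$ over $\Q$, and the fourth is $\sum L''_v\otimes C_v$. Now $r_2\le 3nm^3$, so
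$$r_3\ge r_2\,(m^4-3n^2m^3)=\theta\, m^4\, r_2 .$$

Since $\theta\ge0$, the three inequalities combine to give the result. \qed

\subsection{Main result}\label{sec:main}

\begin{theorem}[Rigidity from One Matrix]\label{thm:main}
Let $m\ge 3n^2$. For every graph $G$ on $n$ vertices,
$$r(G)-\frac{27n^3}{m}\ <\ \frac{\rank M_m(G)}{m^7}\ \le\ r(G).$$
\end{theorem}

\proof The upper bound is Proposition~\ref{prop:upper}. For the lower bound, use Proposition~\ref{prop:lower} together with $\theta^3\ge1-9n^2/m$ and $r(G)<3n$. \qed

Taking $m=27n^3$ gives the formula of Theorem~\ref{thm:intro}. In particular, with this value of $m$:
\begin{itemize}
\item $G$ is rigid if and only if $\rank M_m(G)>(3n-7)\,m^7$;
\item $G$ is independent if and only if $\rank M_m(G)>(|G|-1)\,m^7$.
\end{itemize}

\noindent{\bf Remark.} The equations of $M_m(G)$ can be read without Kronecker products. Let $\mathcal P$ be the space of polynomials in $s_1,s_2,s_3$ whose degrees in these variables are less than $m$, $m^2$ and $m^4$. Each vertex $v$ carries a `velocity' $(\phi^1_v,\phi^2_v,\phi^3_v)\in\mathcal P^3$. For an edge $uv$ with $u<v$, let $Q^i_{uv}$ be the box which has side $[u,v]$ in direction $i$ and side $[0,1]$ in the other two directions. The edge requires that
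$$\sum_{i=1}^3\int_{Q^i_{uv}}(\phi^i_u-\phi^i_v)\,q=0\qquad\mbox{for all }q\in\mathcal P .$$
If $\mathcal P$ were just the constants, this would be the usual equation of a bar, with the joints at the collinear points $(v,v,v)$. Theorem~\ref{thm:main} says that polynomial velocities make these very special points behave like generic ones.

\section{Parallel algorithms}\label{sec:algorithms}

\subsection{The rank, and the structures it determines}

\begin{algorithm}[Generic Rank]\label{alg:rank}
{\rm Given a graph $G$ on $n$ vertices, put $m=27n^3$.\\
\indent{\bf Step 1}: Write down the integer matrix $M=\bigl((2m^4)!\bigr)^3M_m(G)$.\\
\indent{\bf Step 2}: Compute $\rank M$ from the characteristic polynomial of $M^TM$.\\
\indent{\bf Step 3}: Output $\lceil\rank M/m^7\rceil$.}
\end{algorithm}

\begin{theorem}\label{thm:nc}
Algorithm~\ref{alg:rank} computes $r(G)$, and it runs in deterministic $\NC^2$.
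\end{theorem}

\proof The output is correct by Theorem~\ref{thm:main}. The matrix $M$ has $O(n^{23})$ rows and $O(n^{22})$ columns. Every denominator in (\ref{eq:T}) is less than $2m^4$. So each nonzero entry of $M$ is, up to sign, the difference of two products, each of polynomially many integers of $O(\log n)$ bits. All entries can therefore be computed at the same time in $\NC^2$. Step 2 is in $\NC^2$ by Section~\ref{sec:basic}, and Step 3 is a division of integers of $O(\log n)$ bits. \qed

This completes the proof of Theorem~\ref{thm:intro}. A {\it rigid cluster} of $G$ is a maximal set of at least three vertices in which every pair is implied by $G$.

\begin{corollary}\label{cor:structures}
The following can be computed in deterministic $\NC^2$ for every graph $G$:
\begin{itemize}
\item[(a)] whether $G$ is rigid, independent or isostatic;
\item[(b)] the closure of $G$, and the set of edges which lie in a circuit;
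\item[(c)] all rigid clusters of $G$;
\item[(d)] for given integer weights on the edges, a basis of $G$ of minimum weight. When $G$ is rigid, this is a cheapest isostatic spanning subgraph.
\end{itemize}
\end{corollary}

\proof Part (a) is immediate. For (b), compute $r(G)$, $r(G+e)$ and $r(G-e)$ for all pairs $e$ in parallel.

For (c), take a triangle $S$ of the closure, and let $S'$ consist of $S$ and all vertices joined to the whole of $S$ in the closure. Two vertices of $S'-S$ are joined in the closure, because each edge of a $K_5$ is implied by the other nine. So $S'$ is the unique rigid cluster containing $S$. Compute it for all $S$ in parallel.

For (d), sort the edges as $e_1,e_2,\dots$ by weight, and compute the ranks of all initial segments in parallel. The greedy basis consists of the edges $e_i$ at which the rank increases. \qed

\subsection{Packing rigid subgraphs}

Some questions cannot obviously be answered by making many independent rank computations. Here it helps to have the matrix itself, because we can substitute into it once more.

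\begin{theorem}\label{thm:packing}
Given a graph $G$ and an integer $1\le k\le n$, one can decide in deterministic $\NC^2$ whether $G$ has $k$ edge-disjoint rigid spanning subgraphs.
\end{theorem}

\proof We may assume that $G$ has an edge. By the matroid union theorem \cite{oxley}, the largest size of a union of $k$ independent subgraphs of $G$ is
$$u=\min_{F\subseteq G}\bigl(|G-F|+k\,r(F)\bigr).$$
The required subgraphs exist exactly when $u=k(3n-6)$, so it is enough to compute $u$.

Take $m=54kn^3$ and $N=m^7$. Let $W_F$ be the row space of $M_m(F)$, and put
$$g=\min_{F\subseteq G}\bigl(N|G-F|+k\dim W_F\bigr).$$
Theorem~\ref{thm:main} gives $N(u-\frac12)<g\le Nu$. Also $g\le N|G|$.

Form a matrix $\Lambda$ with $N$ rows for each edge $e$. Each of these rows is a generic vector of the direct sum $W_e^{\oplus k}$. That is, each of its $k$ parts is a combination of the $N$ rows of $M_m(e)$, with new indeterminates as coefficients. Then $\Lambda$ is homogeneous linear in $\nu=kN^2|G|$ indeterminates. By Rado's theorem \cite{oxley,lovasz}, generic vectors chosen one from each of the subspaces $U_1,\dots,U_p$ span a space of dimension
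$$\min_{J\subseteq\{1,\dots,p\}}\Bigl(p-|J|+\dim\sum_{j\in J}U_j\Bigr).$$
In our case the minimum is attained when $J$ contains all or none of the rows of each edge. So $\rank\Lambda=g$.

Put $\ell=2\nu N|G|^2$, and obtain $\Lambda^*$ by replacing the indeterminates with $T_1^{(\ell)},\dots,T_\nu^{(\ell)}$. For each $F$, the rows of $\Lambda^*$ which come from $F$ lie in $W_F^{\oplus k}\otimes\Q^\ell$, and there are $\ell N|G-F|$ other rows. Hence $\rank\Lambda^*\le\ell g\le \ell Nu$. On the other hand $\nu g^2\le\ell N/2$, so Lemma~\ref{lem:substitution} gives
$$\rank\Lambda^*\ \ge\ \ell g-\nu g^2\ \ge\ \ell\,(g-N/2)\ >\ \ell N(u-1).$$
Thus $u=\lceil\rank\Lambda^*/(\ell N)\rceil$. The matrix $\Lambda^*$ is explicit and of polynomial size, and we finish as in Theorem~\ref{thm:nc}. \qed

\subsection{Rigidity contains perfect matching}\label{sec:matching}

The next observation shows that any improvement on $\NC^2$ for rigidity would carry over to a basic problem of parallel computation.

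\begin{proposition}
Deciding whether a bipartite graph has a perfect matching reduces, in logarithmic space, to deciding generic rigidity in $3$-space.
\end{proposition}

\proof Let the two sides be $I$ and $J$. We may assume that $|I|=|J|$ and that no vertex is isolated. We may also assume that the vertices of $I$ have degree at most $3$. To arrange this, replace a vertex of $I$ of degree $d>3$ by an alternating path with $d$ vertices in $I$ and $d-1$ new vertices in $J$, and give one of the old edges to each of those $d$ vertices.

Add a complete graph on five new vertices $g_1,\dots,g_5$, which we treat as the ground. Join each $j\in J$ to $g_1$ and $g_2$. Join each $i\in I$ to $g_3$, and then to $g_4$ and $g_5$ as needed to bring its degree up to $4$. Call the result $G$.

If there is no perfect matching, then by Hall's theorem some $J'\subseteq J$ has a set $I'$ of neighbours with $|I'|<|J'|$. The vertices of $I'\cup J'$ meet only $4|I'|+2|J'|<3|I'\cup J'|$ edges. They can move while all other vertices stay fixed, so $G$ is not rigid.

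If there is a perfect matching, place $J$ and the ground generically. Place each $i\in I$ at a generic point of the line through $g_3$ and the partner $j$ of $i$. In any infinitesimal motion which fixes the ground, the two collinear bars at $i$ preserve the distance from $j$ to $g_3$. Together with the bars to $g_1$ and $g_2$, this fixes $j$. Each $i$ is then fixed by its four affinely independent neighbours. So $G$ is rigid. \qed

\section{Mathematical Allostery}\label{sec:allostery}

Finbow-Singh and Whiteley \cite{fw} proposed frameworks as models of allostery, in which bars added at one site remove freedom from a distant site. They worked out this transmission for triangulated tubes. The quantities involved are differences of ranks, so our formula evaluates them for every graph.

A {\it site} is a set $S\subseteq V$. Its {\it internal degrees of freedom} in $G$ are
$$\idof_G(S)=r\bigl(G\cup K(S)\bigr)-r(G).$$
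This is the number of bars we must add within $S$ before every pair in $S$ is implied. The {\it transmission} from $S$ to a second site $S'$ is the freedom which $S'$ loses when $S$ is made into a block:
$$\mathrm{tr}_G(S,S')=\idof_G(S')-\idof_{G\cup K(S)}(S').$$

\begin{corollary}
Given a graph $G$ and sites $S$ and $S'$, one can compute $\idof_G(S)$ and $\mathrm{tr}_G(S,S')$ in deterministic $\NC^2$. Given also a sequence of bars within $S$, to be added one at a time, one can determine in deterministic $\NC^2$ which of them remove a degree of freedom from $S'$.
\end{corollary}

\proof The first two quantities are signed sums of at most four ranks. For the last statement, let $G_i$ be $G$ with the first $i$ bars added, and compute $\idof_{G_i}(S')$ for all $i$ in parallel. \qed

In particular, this applies to spheres with any number of blocks and holes, including those for which the count conjectured in \cite{fw} gives the wrong answer.

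\section{Further work}\label{sec:further}

We close with three problems which our methods leave open.

\subsection{Smaller matrices and explicit points}

The block size $m^7=O(n^{21})$ comes from applying Lemma~\ref{lem:substitution} three times, with no use of the sparsity of the rigidity matrix. We expect that it can be reduced considerably. The extreme case would be block size $1$: an explicit list of $n$ points in $3$-space, with coordinates of polynomially many bits, at which every graph has its generic rank. Our construction does not give such points. Nor does it give a combinatorial algorithm in the style of the pebble game.

\subsection{Higher dimensions}

For fixed $d$, the construction makes sense with $d$ tensor factors, and Lemma~\ref{lem:substitution} can be applied to each in turn. What is missing for $d\ge4$ is Theorem~\ref{thm:sequence}. For example, $K_{6,6}$ is dependent in $4$-space but independent in a cofactor matroid in which every $K_6$ is a circuit \cite{whiteley}. So its dependence cannot be certified by a sequence of copies of $K_6$.

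\subsection{Symmetry}

Finbow-Singh and Whiteley also asked about frameworks which are generic subject to a symmetry. In Proposition~\ref{prop:upper} we used only that the rank is certified by complete subgraphs, whose dependencies survive when the coordinates become matrices. A theorem of this kind for frameworks with a half-turn symmetry would be the natural first step towards an explicit rank formula in that setting. We have not been able to prove one.

\begin{thebibliography}{99}

\bibitem{acm} V. Arvind, A. Chatterjee and P. Mukhopadhyay, Trading determinism for noncommutativity in Edmonds' problem, arXiv:2404.07986 (2024).

\bibitem{berkowitz} S. J. Berkowitz, On computing the determinant in small parallel time using a small number of processors, {\it Inform. Process. Lett.} 18 (1984), 147--150.

\bibitem{matching} A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj and T. Thierauf, Bipartite matching is in NC, preprint (2026).

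\bibitem{cjt1} K. Clinch, B. Jackson and S. Tanigawa, Abstract 3-rigidity and bivariate $C_2^1$-splines I: Whiteley's maximality conjecture, {\it Discrete Analysis} (2022).

\bibitem{cjt2} K. Clinch, B. Jackson and S. Tanigawa, Abstract 3-rigidity and bivariate $C_2^1$-splines II: Combinatorial characterization, {\it Discrete Analysis} (2022).

\bibitem{cook} S. A. Cook, A taxonomy of problems with fast parallel algorithms, {\it Inform. and Control} 64 (1985), 2--22.

\bibitem{ckp} J. Cruickshank, D. Kitson and S. Power, The generic rigidity of triangulated spheres with blocks and holes, {\it J. Combin. Theory Ser. B} 122 (2017), 550--577.

\bibitem{eh} D. Eisenbud and J. Harris, Divisors on general curves and cuspidal rational curves, {\it Invent. Math.} 74 (1983), 371--418.

\bibitem{fw} W. Finbow-Singh and W. Whiteley, Isostatic block and hole frameworks, arXiv:1007.0965 (2010).

\bibitem{gluck} H. Gluck, Almost all simply connected closed surfaces are rigid, in {\it Geometric Topology}, Lecture Notes in Math. 438, Springer (1975), 225--239.

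\bibitem{gss} J. Graver, B. Servatius and H. Servatius, {\it Combinatorial Rigidity}, Graduate Studies in Mathematics 2, Amer. Math. Soc. (1993).

\bibitem{gk} V. Guruswami and S. Kopparty, Explicit subspace designs, {\it Combinatorica} 36 (2016), 161--185.

\bibitem{jjv} B. Jackson, T. Jord\'an and S. Vill\'anyi, Rank contributions of vertices in rigidity matroids of clique covered graphs, arXiv:2607.26266 (2026).

\bibitem{pebble} D. J. Jacobs and B. Hendrickson, An algorithm for two-dimensional rigidity percolation: the pebble game, {\it J. Comput. Phys.} 137 (1997), 346--365.

\bibitem{lovasz} L. Lov\'asz, Flats in matroids and geometric graphs, in {\it Combinatorial Surveys}, Academic Press (1977), 45--86.

\bibitem{oxley} J. Oxley, {\it Matroid Theory}, second edition, Oxford University Press (2011).

\bibitem{whiteley} W. Whiteley, Some matroids from discrete applied geometry, in {\it Matroid Theory}, Contemp. Math. 197, Amer. Math. Soc. (1996), 171--311.

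\bibitem{graverproof} {\it A proof of Graver's maximality conjecture}, preprint, arXiv:2612.32313 (2026).

\bibitem{polytime} {\it A deterministic polynomial time algorithm for generic rigidity in 3 dimensions}, preprint, arXiv:2612.38174 (2026).

\end{thebibliography}

\end{document}
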